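\documentclass[11pt]{amsart}

\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb,mathrsfs}

\newcommand{\FF}{{\mathbf F}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\OO}{{\mathscr O}}
\newcommand{\EE}{{\mathscr E}}
\newcommand{\MM}{{\mathscr M}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\title[Elliptic surfaces with all fibers of rank zero]{Elliptic surfaces with all fibers of rank zero over global function fields}
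\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A non-constant elliptic curve over $\QQ(T)$ is expected to have specializations of positive rank. We show that the corresponding statement is false over every global function field $K$: there is a non-constant elliptic curve over $K(T)$ whose specialization at each point of $\PP^1(K)$ has a finite Mordell--Weil group. The same family has bounded rank over each finite separable extension of $K$.

The examples are quadratic twists of a supersingular curve, and the results are unconditional. In odd characteristic the main step is to prove that, in certain inseparable families of double covers, the $a$-number of the Prym variety is determined by congruence conditions on the parameter. We also deduce that every curve over a finite field of odd characteristic has a ramified double cover with ordinary Prym variety over the same field.
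\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Fix a global field $K$ and an elliptic curve $\EE$ over $K(T)$. We call $\EE$ \emph{non-constant} if it is not isomorphic over $\overline K(T)$ to a curve defined over $\overline K$. If $\EE$ has good reduction at $t\in\PP^1(K)$, we write $\EE_t$ for its fiber there. By a theorem of Silverman \cite{silverman}, the rank of $\EE(K(T))$ is a lower bound for the rank of $\EE_t(K)$, with finitely many exceptions. When the generic rank is $0$ this says nothing, and it never gives an upper bound. We are left with two basic questions.
\begin{enumerate}
\item[(A)] Must a non-constant $\EE$ have a fiber $\EE_t$ of positive rank?
\item[(B)] Is there a non-constant $\EE$ for which the ranks of the groups $\EE_t(K)$ are bounded?
\end{enumerate}

Over $\QQ$, Mazur \cite[Conj.~4]{mazur} conjectured that the set of $t$ for which $\EE_t(\QQ)$ is infinite is either finite or dense in the real line. The first alternative is expected to occur only for constant families, and an affirmative answer to (A) is stated as a conjecture by Ulas \cite[Conj.~5.4]{ulas}. For families of generic rank $0$ this is the weakest form of the expectation that ranks jump under specialization. Such jumps have been established for large classes of geometrically rational elliptic surfaces over number fields, notably by Salgado \cite{salgado}, Koll\'ar--Mella \cite{kollarmella}, and Loughran--Salgado \cite{loughransalgado}. See \cite{caropasten} for the complementary problem of finding fibers where the rank does not jump.

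Over function fields, Tate and Shafarevich \cite{tateshaf} showed that the quadratic twists of a supersingular elliptic curve can have arbitrarily large rank. Conrad, Conrad, and Helfgott \cite{cch} found non-isotrivial families over $\FF_q(u)$ in which, under the parity conjecture, the rank jumps at all but finitely many fibers. There are boundedness results along special sequences of parameters, such as Kummer towers \cite{berger}. To our knowledge, however, neither (A) nor (B) has been decided over any global field.

We answer both questions over all global fields of positive characteristic. For a rational function field the family can be written down at once.

\begin{theorem}\label{explicit}
Let $k$ be a field of characteristic $p>0$, and let $K=k(u)$.
\begin{enumerate}
\item Suppose $p\ne2$, and let $E:y^2=f(x)$ be a supersingular elliptic curve over $k$. For every $t\in K$, each $K$-rational point of
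\begin{equation}\label{oddfamily}
\bigl((t^p+u)^2-1\bigr)\,y^2=f(x)
\end{equation}
is killed by $2$.
\item Suppose $p=2$. For every $t\in K$, the origin is the only $K$-rational point of
\begin{equation}\label{evenfamily}
y^2+y=x^3+\frac{1}{t^2+u}.
\end{equation}
\end{enumerate}
\end{theorem}

In both cases the fiber at $t=\infty$ is a constant curve, so it too has finitely many points if $k$ is finite. In higher genus the family has to be adapted to the field. Our main result is that this can always be done.

\begin{theorem}\label{mainthm}
Let $K$ be any global function field. There is a non-constant elliptic curve $\EE$ over $K(T)$, with good reduction at every point of $\PP^1(K^{\rm sep})$, such that:
\begin{enumerate}
\item the group $\EE_t(K)$ is finite for every $t\in\PP^1(K)$;
\item for each finite separable extension $L/K$, the rank of $\EE_t(L)$ is bounded independently of $t\in\PP^1(L)$.
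\end{enumerate}
\end{theorem}

Thus over these fields the answer to (A) is no and the answer to (B) is yes.

\begin{remark}
Over $\overline K(T)$, our curve $\EE$ is the twist of a supersingular curve $E$ by a double cover of genus $0$. The associated elliptic surface is therefore geometrically rational. Nevertheless its $K$-points are not Zariski dense: by (1) they are torsion in their fibers, and hence are killed by $\#E(k')$, where $k'$ is the quadratic extension of the constant field of $K$.
\end{remark}

\begin{remark}
Separability cannot be omitted from (2). Over $L=\FF_p(u^{1/p})$ the twisting factor in (\ref{oddfamily}) is $((t+u^{1/p})^2-1)^p$, and this runs through all square classes in $L^\times$ by (\ref{conic}) below. If $E$ is defined over $\FF_p$ and has $p+1$ points, the ranks over $L$ are then unbounded by \cite{tateshaf}.
\end{remark}

\begin{remark}
Our families are isotrivial, and their singular fibers lie over inseparable points of $\PP^1_K$. In this respect they resemble the curves that change genus under inseparable extension, whose rational points were studied by Voloch \cite{voloch}. We prove nothing about (A) and (B) for non-isotrivial families or over number fields.
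\end{remark}

The proof of Theorem \ref{mainthm} also gives the following result. Ordinary Prym varieties have mostly been studied for \'etale covers of generic curves (see \cite{ozmanpries}). Here both the curve and the finite field are arbitrary.

\begin{theorem}\label{prymthm}
Let $C$ be a smooth projective geometrically connected curve over a finite field $k$ of odd characteristic. There is a ramified double cover of $C$, defined over $k$, whose Prym variety is ordinary.
\end{theorem}

The argument has four steps. In the first three the characteristic is odd.

\underline{Step 1}: The rank of the twist of a supersingular curve by $\delta\in K^\times$ is at most a constant times $a(\delta)$, the $a$-number of the Prym variety of $K(\sqrt\delta)/K$. This number is the dimension of a space of exact differentials.

\underline{Step 2}: For suitable quadratic polynomials $F$, we identify the spaces of exact differentials attached to all the elements $\delta=F(t^p)$ with a single space. Under this identification the condition of regularity at a place $v$ is independent of $t$, except at finitely many $v$, where it is locally constant in $t$. We use the observation of \cite[\S3]{cch} that an expression such as $t^p+u$ has simple zeros for all $t$ at once, because its derivative does not involve $t$. A periodicity theorem of the same shape, for the M\"obius function of the values of an inseparable polynomial, was proved by Conrad, Conrad, and Gross \cite{ccg}.

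\underline{Step 3}: If $a(\delta)>0$, we place $\delta$ in a family as in Step 2, arranged so that moving $t$ at one place alters a single linear condition there. A suitable move lowers the $a$-number. The strategy of shrinking a Selmer group one place at a time is that of Mazur and Rubin \cite{mazurrubin}. Once $a(\delta)=0$, Step 2 provides a whole family with $a$-number $0$.

\underline{Step 4}: In characteristic $2$ we use descent by the Frobenius isogeny on the Artin--Schreier twists of $y^2+y=x^3$, as in work of Elkies \cite{elkies}. Simple poles of the twisting function are harmless, and well-placed triple poles eliminate the contribution of the base curve.

Steps 1 and 2 occupy \S\ref{cartiersec} and \S\ref{periodsec}, and they yield Theorem \ref{explicit}(1) in \S\ref{ratsec}. Step 3 is in \S\ref{lowersec}, and Step 4 is in \S\ref{twosec}.

Throughout, $K$ is the function field of a smooth projective geometrically connected curve $C$ over a perfect field $k$ of characteristic $p$. We say explicitly when $k$ must be finite. Places $v$ are identified with normalized valuations, and $K_v$, $\OO_v$, $k_v$ are the completion, its valuation ring, and its residue field. We view $k_v$ as a subfield of $\OO_v$. We write $\Omega$ for the space of differentials of $K$, and we put $\Omega_v=K_v\,d\pi$ and $\Omega_v^0=\OO_v\,d\pi$, where $\pi$ is a uniformizer. The notations $K^p$ and $\OO_v^p$ refer to $p$th powers. When $p$ is odd,
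$$m=(p-1)/2.$$

\section{Ranks and exact differentials}\label{cartiersec}

Until \S\ref{twosec} we assume $p\ne2$. The Cartier operator $\CC$ on $\Omega$ or $\Omega_v$ is additive and satisfies $\CC(b^p\eta)=b\,\CC(\eta)$. Its kernel is the space of exact differentials. Locally it is given by
\begin{equation}\label{cartier}
\CC\Bigl(\sum_n c_n\pi^n\,d\pi\Bigr)=\sum_n c_{pn+p-1}^{1/p}\,\pi^n\,d\pi .
\end{equation}
Consequently
\begin{equation}\label{cartierval}
v(\CC\eta)\ge\lfloor v(\eta)/p\rfloor,\quad\text{with equality if } v(\eta)\equiv-1 \bmod p.
\end{equation}

If $u\in K-K^p$, then $1,u,\dots,u^{p-1}$ is a basis of $K$ over $K^p$, of $K_v$ over $K_v^p$, and of $L$ over $L^p$ for every finite separable $L/K$. For all but finitely many $v$ it is also a basis of $\OO_v$ over $\OO_v^p$. The same statements therefore hold for any basis of $K$ over $K^p$.

\begin{lemma}\label{duality}
Let $f_0,\dots,f_{p-1}$ be a basis of $K$ over $K^p$. The map $\eta\mapsto(\CC(f_j\eta))_j$ gives bijections $\Omega\to\Omega^{\oplus p}$ and $\Omega_v\to\Omega_v^{\oplus p}$. If the $f_j$ form a basis of $\OO_v$ over $\OO_v^p$, then it carries $\Omega_v^0$ onto $(\Omega_v^0)^{\oplus p}$.
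\end{lemma}

\begin{proof}
Changing the basis by an invertible matrix $(b_{ij}^p)$ changes the map by the matrix $(b_{ij})$. So it suffices to treat $f_j=u^j$, where in the local statements $u$ is a uniformizer. For $0\le i,j\le p-1$, the differential $\CC(u^j\cdot u^{p-1-i}\,du)$ is $du$ if $i=j$ and is $0$ otherwise. The lemma follows.
\end{proof}

\begin{definition}
For $\delta\in K_v^\times$, let
$$\Lambda_v(\delta)=\{\eta\in\Omega_v: v(\eta)\ge\lfloor v(\delta)/2\rfloor\}.$$
For $\delta\in K^\times$, let
$$N(\delta)=\{\eta\in\Omega:\ \CC(\delta^m\eta)=0,\ \ \eta\in\Lambda_v(\delta)\text{ for all }v\},\qquad a(\delta)=\dim_kN(\delta).$$
\end{definition}

The condition $\eta\in\Lambda_v(\delta)$ says that the differential $\eta/\sqrt\delta$ of $K(\sqrt\delta)$ is regular above $v$. Moreover $\CC(\eta/\sqrt\delta)=\CC(\delta^m\eta)/\sqrt\delta$. Hence $N(\delta)$ is the space of regular exact differentials of the form $\eta/\sqrt\delta$. In particular, $a(\delta)$ depends only on $\delta$ modulo squares.

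If $\delta\notin k^\times K^{\times2}$, let $P_\delta$ be the Prym variety of the double cover of $C$ with function field $K(\sqrt\delta)$. If $\delta\in cK^{\times2}$ with $c\in k^\times$, let $P_\delta$ be the quadratic twist by $c$ of the Jacobian of $C$. Recall that the \emph{$a$-number} of an abelian variety $P$ is the dimension of $\Hom(\alpha_p,P)$ over $\overline k$. It is also the dimension of the kernel of Frobenius on $H^1(P,\OO)$, and of the kernel of the Cartier operator on invariant differentials \cite{oda}. It vanishes exactly when $P$ is ordinary. Since $p$ is odd, the invariant differentials of $P_\delta$ are the regular differentials $\eta/\sqrt\delta$. Thus $a(\delta)$ is the $a$-number of $P_\delta$.

Let $E:y^2=f(x)$ be a supersingular elliptic curve over $k$, and let $E^\delta$ be the curve $\delta y^2=f(x)$ over $K$. We regard $E^\delta(K)$ as a subgroup of $E(K(\sqrt\delta))$, and we call a point \emph{constant} if it lies in $E(\overline k)$. The next lemma is a standard form of $p$-descent (compare \cite{ulmer}).

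\begin{lemma}\label{rankbound}
If $a(\delta)=0$, then every point of $E^\delta(K)$ is constant. If $k$ is finite with $p^e$ elements, then for any $\delta\in K^\times$,
$$\rank E^\delta(K)\le 8e\cdot a(\delta).$$
\end{lemma}

\begin{proof}
A point of $E^\delta(K)$ is a map to $E$ from the curve with function field $K(\sqrt\delta)$, and it is anti-invariant if $\delta$ is not a square. Passing to Jacobians gives a homomorphism $E^\delta(K)\to\Hom_k(P_\delta,E)$ whose kernel is the group of constant points. If $P_\delta$ is ordinary then the target is $0$. This proves the first assertion.

Now let $\#k=p^e$. Constant points are torsion. Let $r$ be the largest integer such that $P_\delta$ contains an abelian subvariety $Q$ that is $k$-isogenous to $E^r$. Then $\Hom_k(P_\delta,E)$ has rank at most $4r$. The Frobenius endomorphism $\phi$ of $Q$ satisfies the same equation $\phi^2-b\phi+p^e=0$ as that of $E$, and $p\mid b$ because $E$ is supersingular. Hence $\phi^2\in p\End(Q)$, so $\phi^2$ kills $H^1(Q,\OO)$. In other words, the $2e$th power of the absolute Frobenius kills this $r$-dimensional space. The $a$-number of $Q$ is therefore at least $r/(2e)$. Since $\Hom(\alpha_p,Q)\subseteq\Hom(\alpha_p,P_\delta)$, we get $r\le2e\cdot a(\delta)$.
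\end{proof}

\section{Periodicity of the $a$-number}\label{periodsec}

Let $F\in K[S]$ be a quadratic polynomial with non-zero discriminant. Its $m$th power has exactly $p$ coefficients:
\begin{equation}\label{Fm}
F(S)^m=\sum_{j=0}^{p-1}f_jS^j .
\end{equation}

\begin{definition}
We call $F$ \emph{admissible} if $f_0,\dots,f_{p-1}$ is a basis of $K$ over $K^p$.
\end{definition}

An admissible polynomial remains admissible over every finite separable extension of $K$.

\begin{example}\label{basicex}
Let $u\in K-K^p$ and $F=(S+u)^2-1$. Then $f_j$ is a polynomial in $u$ over $\FF_p$ of degree $p-1-j$, with leading coefficient $\binom{p-1}{j}=\pm1$. So $F$ is admissible.
\end{example}

Fix an admissible $F$, and write $F(S,Z)$ for the associated binary quadratic form. For $(g,h)\ne(0,0)$ with entries in $K_v$, or in a finite separable extension of $K$, we have
\begin{equation}\label{nonzero}
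F(g^p,h^p)^m=\sum_jf_j\cdot(g^jh^{p-1-j})^p\ne0 .
\end{equation}

Fix also $u\in K-K^p$, and let $F'(S,Z)$ be the binary quadratic form obtained by applying $d/du$ to the coefficients of $F(S,Z)$. Call a place $v$ \emph{good} if the following hold:
\begin{itemize}
\item $v(du)=0$, and $F$ has coefficients in $\OO_v$;
\item the $f_j$ form a basis of $\OO_v$ over $\OO_v^p$;
\item the reductions of $F$ and $F'$ have no common zero in $\PP^1(\overline{k_v})$.
\end{itemize}
Let $\Sigma$ be the set of remaining places.

This set is finite. To see this, we only have to check that $F$ and $F'$ have non-zero resultant. A common zero would be a root $s$ of $F(S)$, necessarily simple and separable over $K$. Differentiating the equation $F(s)=0$ would give $ds=0$. Then $s$ would be a $p$th power in $K(s)$, contrary to (\ref{nonzero}).

Let $X$ be an indeterminate, and for $\eta$ in $\Omega$ or $\Omega_v$ define
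\begin{equation}\label{lambda}
\lambda(\eta)=\sum_{j=0}^{p-1}\CC(f_j\eta)\,X^j .
\end{equation}
By Lemma \ref{duality}, $\lambda$ is a bijection onto the space of polynomials of degree at most $p-1$ with coefficients in $\Omega$ (resp.\ $\Omega_v$). Its value at $X=t$ is
\begin{equation}\label{evaluate}
\lambda(\eta)(t)=\CC\bigl(F(t^p)^m\eta\bigr).
\end{equation}
So the exactness condition in the definition of $N(F(t^p))$ says that $\lambda(\eta)$ is divisible by $X-t$. We shall use the quotient as a coordinate for $\eta$.

Let $V$ (resp.\ $V_v$) be the space of polynomials of degree at most $p-2$ with coefficients in $\Omega$ (resp.\ $\Omega_v$). For $t=(g:h)\in\PP^1(K_v)$, put
\begin{equation}\label{lattice}
\MM_v(t)=\bigl\{M\in V_v:\ (hX-g)M\in\lambda\bigl(\Lambda_v(F(g^p,h^p))\bigr)\bigr\}.
\end{equation}
Multiplying $(g,h)$ by $c$ multiplies $\Lambda_v(F(g^p,h^p))$ by $c^p$, and so multiplies its image under $\lambda$ by $c$. Hence (\ref{lattice}) depends only on $t$.

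\begin{theorem}\label{periodic}
Let $F$ be admissible.
\begin{enumerate}
\item For $t\in K$, the map $\eta\mapsto\lambda(\eta)/(X-t)$ is a $k$-semilinear bijection from $N(F(t^p))$ onto
$$\{M\in V: M\in\MM_v(t)\text{ for all }v\}.$$
\item If $v\notin\Sigma$, then for every $t\in\PP^1(K_v)$ the set $\MM_v(t)$ consists of the $M\in V_v$ with coefficients in $\Omega_v^0$.
\item For every $v$, the function $t\mapsto\MM_v(t)$ is locally constant on $\PP^1(K_v)$.
\end{enumerate}
In particular, $a(F(t^p))=a(F(0))$ for all $t\in K$ that are sufficiently close to $0$ at the places in $\Sigma$. If $k$ is finite, then $a(F(t^p))$ is bounded as $t$ ranges over $K$.
\end{theorem}

\begin{proof}
Part (1) follows from (\ref{evaluate}) and the bijectivity of $\lambda$.

For (2), choose $g,h\in\OO_v$ with at least one of them a unit, and let $\delta=F(g^p,h^p)$. Since $p$th powers have derivative $0$, we have $d\delta/du=F'(g^p,h^p)$. If $v(\delta)\ge2$, then both $F$ and $F'$ vanish at $(g^p:h^p)$ modulo $v$, and this has been excluded. So $v(\delta)$ is $0$ or $1$, and in either case $\Lambda_v(\delta)=\Omega_v^0$. By Lemma \ref{duality}, the condition in (\ref{lattice}) is that $(hX-g)M$ has coefficients in $\Omega_v^0$. By Gauss's lemma this holds if and only if $M$ has coefficients in $\Omega_v^0$.

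For (3), fix $(g,h)$. By (\ref{nonzero}), the valuation of $F(g_1^p,h_1^p)$ is constant for $(g_1,h_1)$ near $(g,h)$. So the $\OO_v$-lattice on the right side of the condition in (\ref{lattice}) is constant there. Let $\|\cdot\|$ be the norm with this lattice as unit ball. The linear map $M\mapsto(hX-g)M$ on the finite-dimensional space $V_v$ is injective. Hence, for $(g_1,h_1)$ close enough to $(g,h)$ and all $M\ne0$,
$$\|(h_1X-g_1)M-(hX-g)M\|<\|(hX-g)M\|.$$
The two products then have the same norm, which proves (3).

The statement about $t$ near $0$ is immediate from (1)--(3). If $k$ is finite then $\PP^1(K_v)$ is compact. Only finitely many collections $(\MM_v(t))_v$ therefore occur, and $a(F(t^p))$ takes finitely many values.
\end{proof}

\section{Rank zero I. The rational function field}\label{ratsec}

When $K=k(u)$, the polynomial of Example \ref{basicex} has only one bad place, and we can compute there directly.

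\begin{theorem}\label{ordinary}
Let $K=k(u)$. For every $t\in K$ we have $a((t^p+u)^2-1)=0$. That is, the smooth projective model of the curve $y^2=(t(u)^p+u)^2-1$ is ordinary.
\end{theorem}

\begin{proof}
Let $F=(S+u)^2-1$. By Example \ref{basicex}, the $f_j$ form a basis of $k[u]$ over $k[u]^p$. The forms $F=(S+uZ)^2-Z^2$ and $F'=2Z(S+uZ)$ have no common zero modulo any finite place. So every finite place is good.

Take $\eta\in N(F(t^p))$, and write $\lambda(\eta)=(X-t)M$. By Theorem \ref{periodic}, the coefficients of $M$ are regular at the finite places. Let $v$ be the infinite place, and put $\mu=\min(0,v(t))$. Since $v(u)=-1$ is not divisible by $p$, we have $v(t^p+u)=\min(pv(t),-1)$. The condition $\eta\in\Lambda_v(F(t^p))$ thus gives
$$v(\eta)\ge\min(pv(t),-1)\ge p\mu-1 .$$
As $v(f_j)\ge1-p$, it follows from (\ref{cartierval}) that every coefficient of $\lambda(\eta)$ has valuation at least $\mu-1$. The least valuation of a coefficient of $X-t$ is $\mu$. By Gauss's lemma, the coefficients of $M$ have valuation at least $-1$.

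A differential on $\PP^1$ whose only possible pole is a simple pole at $\infty$ is zero. Therefore $M=0$ and $\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{explicit}(1)$]
We may assume that $k$ is algebraically closed. Let $\delta=(t^p+u)^2-1$. By Theorem \ref{ordinary} and Lemma \ref{rankbound}, every point of $E^\delta(K)$ is constant. The function $t^p+u-1$ has a pole at $\infty$, so it has a zero at some finite place. This zero is simple because the derivative is $1$. Hence $\delta$ is not a square. A constant point of $E^\delta(K)$ is then both fixed and negated by the non-trivial automorphism of $K(\sqrt\delta)/K$, so it is killed by $2$.
\end{proof}

\section{Rank zero II. Lowering the $a$-number}\label{lowersec}

In this section $k$ is finite, of odd order $q$, and $C$ is arbitrary. We need one $\delta$ with $a(\delta)=0$ in order to apply Theorem \ref{periodic}. We shall obtain it from that same theorem, applied to a different polynomial $F$.

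For $0\le j\le p-1$, let $L_j\in\FF_p[Y]$ be the reduction of the $j$th Legendre polynomial. The Legendre polynomials have coefficients in $\ZZ[1/2]$ and generating series $(1-2YS+S^2)^{-1/2}$. In characteristic $p$, the $p$th power of this series is $1$ modulo $S^p$. Hence
\begin{equation}\label{legendre}
(1-2YS+S^2)^m=\sum_{j=0}^{p-1}L_j(Y)S^j .
\end{equation}
We need the following classical facts.

\begin{lemma}\label{legendrelemma}
Each $L_j$ is non-zero, and its roots are simple and different from $\pm1$. The polynomial $L_m$ is non-constant and has no root in common with $L_{m+1}$.
\end{lemma}

\begin{proof}
We have $L_j(\pm1)=(\pm1)^j$ and $\deg L_j\le j<p$. A root other than $\pm1$ with multiplicity between $2$ and $p-1$ is incompatible with the equation
$$(1-Y^2)L_j''-2YL_j'+j(j+1)L_j=0.$$
The coefficient of $Y^m$ in $L_m$ is $2^{-m}\binom{p-1}{m}\ne0$. Finally, the recurrence $(j+1)L_{j+1}=(2j+1)YL_j-jL_{j-1}$ shows that a common root of $L_{m+1}$ and $L_m$ would be a root of $L_{m-1},\dots,L_0$. But $L_0=1$.
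\end{proof}

\begin{theorem}\label{lower}
If $\delta\in K^\times$ and $a(\delta)>0$, then there is $\delta_1\in K^\times$ with $a(\delta_1)<a(\delta)$.
\end{theorem}

We first set up the proof. Fix a non-zero $\eta\in N(\delta)$. Choose a place $v$ such that
$$v(\delta)=v(\eta)=0$$
and such that $k_v$ contains a root $\alpha_0$ of $L_m$. Choose a uniformizer $\pi\in K$ at $v$, and an element $\alpha\in K$ with $v(\alpha-\alpha_0)=p$. Put $z=\pi^{p-2}$ and
\begin{equation}\label{auxF}
F(S)=\delta\,(1-2\alpha zS+z^2S^2).
\end{equation}
Then $F(0)=\delta$, and the discriminant is non-zero because $\alpha_0\ne\pm1$.

By (\ref{legendre}) we have $f_j=\delta^mL_j(\alpha)z^j$. Let $\nu_j=1$ if $L_j(\alpha_0)=0$, and let $\nu_j=0$ otherwise. By Lemma \ref{legendrelemma},
\begin{equation}\label{fval}
v(f_j)=(p-2)j+p\nu_j,\qquad \nu_0=0,\quad\nu_m=1,\quad\nu_{m+1}=0 .
\end{equation}
These valuations are distinct modulo $p$, so $F$ is admissible. We note that
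\begin{equation}\label{fmid}
v(f_m)=pm+1,\qquad v(f_{m+1})=pm-1 .
\end{equation}

Put $n_j=\lfloor v(f_j)/p\rfloor$. Then $n_0=0$, and
$$n_j=\begin{cases}j-1+\nu_j&\text{ if }1\le j\le m,\\ j-2+\nu_j&\text{ if }m<j\le p-1.\end{cases}$$
The point of the choice (\ref{auxF}) is that this sequence drops exactly once:
\begin{equation}\label{drop}
n_j\le n_{j+1}\ \text{ for } j\ne m,\qquad n_m=m,\qquad n_{m-1}\le n_{m+1}=m-1 .
\end{equation}
We write elements of $V_v$ as $M=\sum_{j=0}^{p-2}M_jX^j$.

\begin{lemma}\label{onecondition}
For $t\in\OO_v$, an element $M\in V_v$ lies in $\MM_v(t)$ if and only if
\begin{equation}\label{fixedcond}
v(M_j)\ge n_{j+1}\ \text{ for } j\ne m-1,\qquad v(M_{m-1})\ge m-1,
\end{equation}
and
\begin{equation}\label{movingcond}
v(M_{m-1}-tM_m)\ge m .
\end{equation}
\end{lemma}

\begin{proof}
Since $v(z)>0$, the element $F(t^p)$ is a unit, so $\Lambda_v(F(t^p))=\Omega_v^0$. The elements $\pi^{-pn_j}f_j$ have valuations $0,\dots,p-1$ in some order, so they form a basis of $\OO_v$ over $\OO_v^p$. By Lemma \ref{duality}, $\lambda(\Omega_v^0)$ consists of the polynomials whose $j$th coefficient has valuation at least $n_j$ for each $j$. With the convention $M_{-1}=M_{p-1}=0$, the conditions defining $\MM_v(t)$ are therefore
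$$v(M_{j-1}-tM_j)\ge n_j\qquad(0\le j\le p-1).$$

We read these in decreasing order of $j$. Whenever we already know that $v(M_j)\ge n_j$, the $j$th condition is equivalent to $v(M_{j-1})\ge n_j$. By (\ref{drop}) this applies to all $j>m$, and in particular it gives $v(M_m)\ge m-1$. The condition for $j=m$ is (\ref{movingcond}), and it implies $v(M_{m-1})\ge m-1\ge n_{m-1}$. By (\ref{drop}) again, the same simplification now applies to all $j<m$.
\end{proof}

Let $H$ be the $k$-vector space of all $M\in V$ that satisfy (\ref{fixedcond}) and lie in $\MM_w(0)$ for every place $w\ne v$. Define $k$-linear maps
$$A,B:H\to k_v$$
by taking the coefficient of $\pi^{m-1}d\pi$ in $M_{m-1}$ and in $M_m$, respectively. By Theorem \ref{periodic}(1) and Lemma \ref{onecondition}, $N(\delta)$ is identified with $\ker A$. In particular, $H$ is finite-dimensional.

Given $\tau\in k_v$, weak approximation provides $t\in K$ that is integral at $v$ with residue $\tau$, and that is as close to $0$ as we wish at the other places of $\Sigma$. By Theorem \ref{periodic} and Lemma \ref{onecondition}, for such $t$ we have
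\begin{equation}\label{pencil}
a(F(t^p))=\dim_k\ker(A-\tau B).
\end{equation}

The next proof uses the natural pairing on exact differentials, which goes back to Raynaud \cite[\S4]{raynaud}.

\begin{lemma}\label{AB}
The map $B$ is non-zero on $\ker A$, and $A$ is not surjective.
\end{lemma}

\begin{proof}
The element $M=\lambda(\eta)/X$ of $\ker A$ has $M_m=\CC(f_{m+1}\eta)$. By (\ref{fmid}) and (\ref{cartierval}), $v(M_m)=m-1$. So $B(M)\ne0$.

Now let $M\in H$ be arbitrary, and define $\xi\in\Omega$ by $\lambda(\xi)=XM$. Then $\CC(\delta^m\xi)=0$, and $\xi\in\Lambda_w(\delta)$ for all $w\ne v$. Condition (\ref{fixedcond}) gives
\begin{equation}\label{xibounds}
v(\CC(f_j\xi))\ge n_j\ \text{ for }j\ne m,\qquad v(\CC(f_m\xi))\ge m-1 .
\end{equation}

We claim that $v(\xi)\ge-2$. Suppose that $v(\xi)\le-3$, and choose $j$ with $v(f_j\xi)\equiv-1\bmod p$. As $v(f_j\xi)<v(f_j)\le pn_j+p-1$, (\ref{cartierval}) gives $v(\CC(f_j\xi))<n_j$. By (\ref{xibounds}) we must have $j=m$. But $v(f_m\xi)<pm-1$ by (\ref{fmid}), so $v(\CC(f_m\xi))<m-1$. This contradicts (\ref{xibounds}) and proves the claim.

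Let $b(\xi)\in k_v$ be the coefficient of $\pi^{-2}d\pi$ in $\xi$. Since $M_{m-1}=\CC(f_m\xi)$, formulas (\ref{cartier}) and (\ref{fmid}) give
\begin{equation}\label{Ab}
A(M)^p=c_1\,b(\xi),
\end{equation}
where $c_1\in k_v^\times$ is the leading coefficient of $f_m$.

Write $\delta^m\eta=dg$ with $g\in K$, and let $\omega=\delta^{m-p}\xi$. The differential $\omega$ is exact. We apply the residue theorem to $g\omega$. At any place $w$, removing from the Laurent series of $g$ the terms with exponent divisible by $p$ leaves an element $g_w$ with $g-g_w\in K_w^p$ and $w(g_w)=w(dg)+1$. A $p$th power times an exact differential is exact, so $g\omega$ and $g_w\omega$ have the same residue at $w$. Also
$$w(g_w\omega)=w(\eta)+w(\xi)+1-w(\delta).$$
For $w\ne v$ this is at least $2\lfloor w(\delta)/2\rfloor+1-w(\delta)\ge0$, so the residue is $0$. At $v$ the element $g_v$ is a uniformizer and $\delta$ is a unit. The residue there is $c_2\,b(\xi)$, with $c_2\in k_v^\times$ independent of $M$. Using (\ref{Ab}), we conclude that
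$$\Tr_{k_v/k}\bigl(c_2c_1^{-1}A(M)^p\bigr)=0$$
for all $M\in H$. Hence $A$ is not surjective.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{lower}$]
Let $\rho$ be the rank of $A$. By (\ref{pencil}), it suffices to find $\tau\in k_v$ such that $A-\tau B$ has rank greater than $\rho$.

By Lemma \ref{AB} there are $e_0\in\ker A$ and $\tau_0\in k_v$ with $\tau_0B(e_0)\notin A(H)$. Choose $e_1,\dots,e_\rho\in H$ whose images form a basis of $A(H)$. Extend scalars from $k$ to $\overline k$, and let $s\in\overline k$. The vectors
$$\tau_0B(e_0),\quad(A-s\tau_0B)(e_1),\quad\dots,\quad(A-s\tau_0B)(e_\rho)$$
are independent when $s=0$, and hence for all but finitely many $s$. Since $(A-s\tau_0B)(e_0)=-s\tau_0B(e_0)$, the map $A-s\tau_0B$ has rank greater than $\rho$ for some $s\in\overline k$.

It remains to return to the finite field. Let $n=[k_v:k]$, and identify $k_v\otimes_k\overline k$ with $\overline k^{\,n}$ by means of the $n$ embeddings of $k_v$. The matrix of $A-\tau B$ then has rows $A_i-\tau^{q^i}B_i$ for $0\le i<n$. By the preceding paragraph, the matrix with rows $A_i-Y_iB_i$ has a minor of size $\rho+1$ that is a non-zero polynomial in the indeterminates $Y_0,\dots,Y_{n-1}$. This polynomial has degree at most $1$ in each $Y_i$. The substitution $Y_i=Y^{q^i}$ therefore turns it into a non-zero polynomial in $Y$ of degree less than $q^n$. Some $\tau\in k_v$ is not a root, and this $\tau$ has the required property.
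\end{proof}

\begin{proof}[Proof of Theorem $\ref{prymthm}$, and of Theorem $\ref{mainthm}$ for odd $p$]
By repeated use of Theorem \ref{lower}, there is $\delta\in K^\times$ with $a(\delta)=0$. After multiplying by a square we may assume that $\delta\notin K^p$. Put $u=(1+\delta)/(1-\delta)$. Then $u\notin K^p$, and
\begin{equation}\label{conic}
u^2-1=\delta\cdot\Bigl(\frac{2}{1-\delta}\Bigr)^2 .
\end{equation}
From now on let $F=(S+u)^2-1$, and let $\Sigma$ be its set of bad places. This polynomial is admissible and $a(F(0))=0$. By Theorem \ref{periodic} there is an integer $n$ such that
\begin{equation}\label{nearzero}
a(F(s^p))=0\quad\text{whenever } s\in K \text{ and } v(s)\ge n\text{ for all }v\in\Sigma .
\end{equation}

Take a place $w\notin\Sigma$, and choose $s$ as in (\ref{nearzero}) with $s^p+u\equiv1$ modulo $w$. Then $F(s^p)$ has a simple zero at $w$. The corresponding double cover is ramified and has ordinary Prym variety, which proves Theorem \ref{prymthm}.

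Next we construct a rational function all of whose values on $\PP^1(K)$ satisfy the condition in (\ref{nearzero}). For $t\in K$ the differential of $t^p+u$ is $du$, so at every place
\begin{equation}\label{simplezeros}
v(t^p+u)\le v(du)+1 .
\end{equation}
Choose $\varepsilon\in K^\times$ with $v(\varepsilon)\ge n+v(du)+1$ for all $v\in\Sigma$, and put
$$s(T)=\frac{\varepsilon}{T^p+u}.$$
Let $E:y^2=f(x)$ be a supersingular elliptic curve over $k$; such a curve exists already over $\FF_p$. Define
\begin{equation}\label{generalfamily}
\EE:\quad F\bigl(s(T)^p\bigr)\,y^2=f(x).
\end{equation}

Over $\overline K$, the map $T\mapsto s(T)^p$ is purely inseparable of degree $p^2$. Hence $F(s(T)^p)$ has two zeros, each of odd order $p^2$, and one pole, of even order. So $\EE$ has exactly two singular geometric fibers, and it is non-constant.

Let $L/K$ be finite and separable, and let $t\in\PP^1(L)$. Since $u\notin L^p$, the value $s(t)$ lies in $L$, and $F(s(t)^p)\ne0$ by (\ref{nonzero}). Thus $\EE$ has good reduction at $t$, and $\EE_t$ is the twist of $E$ by $F(s(t)^p)$. As $F$ is admissible over $L$, part (2) of Theorem \ref{mainthm} follows from Theorem \ref{periodic} and Lemma \ref{rankbound}, both applied over $L$.

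Finally let $t\in\PP^1(K)$. By (\ref{simplezeros}) we have $v(s(t))\ge n$ for all $v\in\Sigma$, so $a(F(s(t)^p))=0$. By Lemma \ref{rankbound} every point of $\EE_t(K)$ is constant. Such a point is defined over the quadratic extension of $k$, so $\EE_t(K)$ is finite. This proves part (1).
\end{proof}

\section{Rank zero III. Characteristic $2$}\label{twosec}

Now let $p=2$, and let $E$ be the curve $y^2+y=x^3$ over $\FF_2$. It has no geometric point of order $2$, its invariant differential is $dx$, and its Frobenius endomorphism $\phi$ satisfies $\phi^2=-2$. For $h\in K$ let
$$E^h:\quad y^2+y=x^3+h .$$
If $\theta^2+\theta=h$, then $(x,y)\mapsto(x,y+\theta)$ embeds $E^h(K)$ into $E(K(\theta))$. The image is the group of anti-invariant points if $\theta\notin K$, and it is the whole group otherwise. In either case it is stable under $\phi$.

For $P=(x,y)\in E^h(K)$ put $\partial P=dx\in\Omega$, and put $\partial O=0$. Over $K(\theta)$, this is the pullback of the invariant differential along the map to $E$ defined by $P$. So $\partial$ is a homomorphism, and $\partial P$ is regular as a differential of $K(\theta)$.

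\begin{lemma}\label{twodescent}
\begin{enumerate}
\item The kernel of $\partial$ is $\phi(E^h(K))$. If $k$ is finite, then
$$\rank E^h(K)\le2\dim_{\FF_2}\partial(E^h(K)).$$
\item If $v(h)\ge-n$ with $n\ge0$, then $v(\partial P)\ge-(n+1)/2$ for all $P\in E^h(K)$. If $v(h)\ge-2$, then $\partial P$ is regular at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly $\partial\phi=0$. If $dx=0$, then $d(y+\theta)=x^2dx=0$, so $P=\phi(P_1)$ for some $P_1\in E(K(\theta))$. Since $\phi$ is injective on points, $P_1$ lies in $E^h(K)$. This determines the kernel. As $\phi^2=-2$, the order of $E^h(K)/2E^h(K)$ is at most the square of the order of the image of $\partial$. The rank bound now follows from the Mordell--Weil theorem.

For (2), there is nothing to prove if $K(\theta)/K$ is unramified at $v$. Otherwise the different has exponent $n_1+1$, where $n_1$ is odd and $n_1\le n$. Regularity over $K(\theta)$ gives $2v(\partial P)+n_1+1\ge0$. If $n\le2$ then $n_1=1$, so $v(\partial P)\ge-1$. In characteristic $2$ a non-zero exact differential has even valuation, so in fact $v(\partial P)\ge0$.
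\end{proof}

\begin{proof}[Proof of Theorem $\ref{explicit}(2)$]
We may assume that $k$ is algebraically closed. The function $t^2+u$ has a pole at $\infty$ and has derivative $1$. So $h=1/(t^2+u)$ has at least one pole, and all its poles are simple. By Lemma \ref{twodescent}(2), each $\partial P$ is a regular differential on $\PP^1$, and hence is $0$. By Lemma \ref{twodescent}(1), every point is divisible by all powers of $\phi$. A point $(x,y)\ne O$ would therefore have $x\in k$. This is impossible, because $y^2+y=x^3+h$ cannot have a simple pole.
\end{proof}

From now on $k$ is finite. A curve $C$ that is not ordinary has non-zero regular exact differentials, and we must prevent these from being values of $\partial$. We do this with triple poles.

\begin{lemma}\label{triple}
Let $\pi$ be a uniformizer at $v$, and suppose that $v(h-\pi^{-3})>0$. For every $P\in E^h(K)$,
$$\partial P\equiv(\zeta\pi^{-2}+b^4+b)\,d\pi \bmod \pi\Omega_v^0$$
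for some $\zeta,b\in k_v$ with $\zeta^4=\zeta$.
\end{lemma}

\begin{proof}
We work over $K_v$. By Hensel's lemma, a translation of $y$ reduces us to the case $h=\pi^{-3}$. Then $K_v(\theta)/K_v$ is ramified, and $P_0=(\pi^{-1},\theta)$ is a point of $E$ that is negated by the non-trivial automorphism $\sigma$.

On $E$, the formal parameter $z=x/y$ and the function $w=1/y$ satisfy $w+w^2=z^3$. It follows that $dw=z^2dz$, that $dx=d(z/w)=dz$, and that negation is given by
$$\iota(z)=\frac{z}{1+w}=z+z^4+O(z^{10}).$$
We write $z$ also for the value of this parameter at $P_0$. It is a uniformizer of $K_v(\theta)$, and
$$\sigma z=\iota(z),\qquad \pi=z^2+O(z^5),\qquad dz=\pi^{-2}d\pi .$$

Since $\sigma P=-P$, the reduction of $P$ in $E(k_v)$ is killed by $2$ and so is $O$. Thus $P$ has a formal parameter $\psi(z)=\sum_{i\ge1}\psi_iz^i$ with $\psi_i\in k_v$, and $\psi(\iota(z))=\iota(\psi(z))$. Modulo $z^9$, this equation reads
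$$\psi_1z^4+\psi_3z^6+(\psi_5+\psi_2)z^8=\psi_1^4z^4+\psi_2^4z^8 .$$
Hence $\psi_1^4=\psi_1$, $\psi_3=0$, and $\psi_5=\psi_2^4+\psi_2$. Finally,
$$\partial P=\psi'(z)\,dz=\bigl(\psi_1+\psi_5\pi^2+O(z^6)\bigr)\,\pi^{-2}d\pi ,$$
so we may take $\zeta=\psi_1$ and $b=\psi_2$.
\end{proof}

Let $N$ be the space of regular exact differentials on $C$, and let $\FF=k\cap\FF_4$. There are infinitely many places $v$ with $k_v\cap\FF_4=\FF$, since all places of odd degree qualify. Such a place, together with a uniformizer $\pi$, defines an $\FF$-linear functional
$$\ell_{v,\pi}:N\to\FF,\qquad \eta\mapsto\Tr_{k_v/\FF}\bigl((\eta/d\pi)(v)\bigr).$$
If $\eta$ does not vanish at $v$, then $\ell_{v,\pi}(\eta)\ne0$ after $\pi$ is multiplied by a suitable unit. We can therefore choose distinct such places $v_1,\dots,v_r$, with uniformizers $\pi_1,\dots,\pi_r$, so that the functionals $\ell_i=\ell_{v_i,\pi_i}$ form a basis of the $\FF$-dual of $N$.

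\begin{theorem}\label{twozero}
Suppose that $h\in K$ satisfies $v_i(h-\pi_i^{-3})>0$ for all $i$, and $v(h)\ge-2$ at every other place $v$. Then $E^h(K)$ is finite.
\end{theorem}

\begin{proof}
By Lemma \ref{twodescent}(1), it suffices to prove that $\partial P=0$ for each $P\in E^h(K)$. By Lemma \ref{twodescent}(2), $\partial P$ is regular away from the $v_i$. At $v_i$ it has the form given in Lemma \ref{triple}, with constants $\zeta_i\in\FF$ and $b_i\in k_{v_i}$.

Let $\eta=dg\in N$. We apply the residue theorem to $g\,\partial P$. At each place, $g$ is the sum of a square and a power series involving only odd positive powers of the uniformizer. The square contributes nothing to the residue, because $\partial P$ is exact. So the residue is $0$ away from the $v_i$, and at $v_i$ it is $\zeta_i\cdot(\eta/d\pi_i)(v_i)$. Taking traces down to $\FF$ gives $\sum_i\zeta_i\ell_i(\eta)=0$.

This holds for all $\eta\in N$, so every $\zeta_i$ is $0$. Hence $\partial P\in N$. Now
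$$\ell_i(\partial P)=\Tr_{k_{v_i}/\FF}(b_i^4+b_i)=0$$
for all $i$, so $\partial P=0$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{mainthm}$ for $p=2$]
Fix $u\in K-K^2$. Let $R$ be a reduced effective divisor of large degree, disjoint from the $v_i$. By the Riemann--Roch theorem, there is $h_0\in K$ with $v_i(h_0-\pi_i^{-3})>0$ for all $i$, whose other poles are simple and lie in $R$. There is also $\varepsilon\in K^\times$ with
$$\operatorname{div}(\varepsilon)\ge\operatorname{div}(du)+2\sum_iv_i-R .$$
Define
\begin{equation}\label{twofamily}
\EE:\quad y^2+y=x^3+h(T),\qquad h(T)=h_0+\frac{\varepsilon}{T^2+u}.
\end{equation}
The only pole of $h(T)$ is $T=\sqrt u$, so $\EE$ has good reduction at every point of $\PP^1(K^{\rm sep})$. Over $\overline K$, the function $h(T)$ defines the same Artin--Schreier extension as $\sqrt\varepsilon/(T+\sqrt u)$. This extension is ramified, so $\EE$ is non-constant.

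Let $L/K$ be finite and separable, so that $du$ is a non-zero differential of $L$. As in (\ref{simplezeros}), for every $t\in\PP^1(L)$ and every place $v$ of $L$ we have
\begin{equation}\label{twoest}
v(h(t)-h_0)\ge v(\varepsilon)-v(du)-1 .
\end{equation}
When $L=K$, the right side is at least $1$ at each $v_i$ and at least $-2$ elsewhere. So Theorem \ref{twozero} applies to $h(t)$, and this proves part (1).

For general $L$, (\ref{twoest}) gives a lower bound for $v(h(t))$ that is independent of $t$ and equals $-1$ at all but finitely many places. By Lemma \ref{twodescent}(2), all the groups $\partial(\EE_t(L))$ lie in one finite space of differentials. Part (2) now follows from Lemma \ref{twodescent}(1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{berger} L. Berger, \emph{Elliptic curves with bounded ranks in function field towers}, arXiv:1105.6083.

\bibitem{caropasten} J. Caro and H. Pasten, \emph{On the fibres of an elliptic surface where the rank does not jump}, arXiv:2210.14181.

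\bibitem{ccg} B. Conrad, K. Conrad, and R. Gross, \emph{Prime specialization in genus $0$}, Trans. Amer. Math. Soc. \textbf{360} (2008), 2867--2908.

\bibitem{cch} B. Conrad, K. Conrad, and H. Helfgott, \emph{Root numbers and ranks in positive characteristic}, Adv. Math. \textbf{198} (2005), 684--731.

\bibitem{elkies} N. Elkies, \emph{Mordell--Weil lattices in characteristic $2$. I. Construction and first properties}, Internat. Math. Res. Notices (1994), 343--361.

\bibitem{kollarmella} J. Koll\'ar and M. Mella, \emph{Quadratic families of elliptic curves and unirationality of degree $1$ conic bundles}, Amer. J. Math. \textbf{139} (2017), 915--936.

\bibitem{loughransalgado} D. Loughran and C. Salgado, \emph{Rank jumps on elliptic surfaces and the Hilbert property}, Ann. Inst. Fourier \textbf{72} (2022), 617--638.

\bibitem{mazur} B. Mazur, \emph{The topology of rational points}, Experiment. Math. \textbf{1} (1992), 35--45.

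\bibitem{mazurrubin} B. Mazur and K. Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. \textbf{181} (2010), 541--575.

\bibitem{oda} T. Oda, \emph{The first de Rham cohomology group and Dieudonn\'e modules}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{2} (1969), 63--135.

\bibitem{ozmanpries} E. Ozman and R. Pries, \emph{Ordinary and almost ordinary Prym varieties}, arXiv:1502.05959.

\bibitem{raynaud} M. Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France \textbf{110} (1982), 103--125.

\bibitem{salgado} C. Salgado, \emph{On the rank of the fibers of rational elliptic surfaces}, Algebra Number Theory \textbf{6} (2012), 1289--1314.

\bibitem{silverman} J. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. Reine Angew. Math. \textbf{342} (1983), 197--211.

\bibitem{tateshaf} J. Tate and I. R. Shafarevich, \emph{The rank of elliptic curves}, Dokl. Akad. Nauk SSSR \textbf{175} (1967), 770--773.

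\bibitem{ulas} M. Ulas, \emph{Rational points on certain elliptic surfaces}, Acta Arith. \textbf{129} (2007), 167--185; numbering as in arXiv:0705.2955.

\bibitem{ulmer} D. Ulmer, \emph{$p$-descent in characteristic $p$}, Duke Math. J. \textbf{62} (1991), 237--265.

\bibitem{voloch} J. F. Voloch, \emph{A Diophantine problem on algebraic curves over function fields of positive characteristic}, Bull. Soc. Math. France \textbf{119} (1991), 121--126.

\end{thebibliography}

\end{document}
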